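\documentclass[11pt,letterpaper,reqno]{amsart}

\usepackage{mathtools,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\hypersetup{colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{First-order transitions for the Potts model on amenable graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the ferromagnetic $q$-color Potts model, and more generally the random cluster model with real $q$, has a discontinuous phase transition on every amenable transitive graph of superlinear growth once $q$ exceeds an absolute constant. The constant depends neither on the degree nor on the geometry of the graph. In particular, one value of $q$ suffices for $\bZ^n$ in all dimensions $n\ge2$. \\
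The proof is a Peierls argument. Its entropy is controlled by counting cuts with Karger's contraction algorithm. Its energy is controlled by a substitute for the chessboard estimate, which we derive from monotonicity alone. \\
We also determine the critical point and the size of the jump as $q\to\infty$, uniformly over all such graphs.
\end{abstract}

\maketitle

\section{Introduction}

The random cluster model on a finite graph $(V,E)$, with cluster weight $q\ge1$ and inverse temperature $\beta>0$, has partition function
\begin{equation}\label{eq:Z}
\sum_{\omega\subseteq E}(e^\beta-1)^{|\omega|}q^{k(\omega)},
\end{equation}
where $k(\omega)$ is the number of components, or \emph{clusters}, of $(V,\omega)$. For integer $q$ this is the partition function of the ferromagnetic $q$-color Potts model. On an infinite transitive graph, wired and free boundary conditions give limiting measures $\phi^1_\beta$ and $\phi^0_\beta$. Write $C_x$ for the cluster of a vertex $x$, and let
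\[
\theta(\beta)=\phi^1_\beta(|C_x|=\infty),\qquad \beta_c=\inf\{\beta:\theta(\beta)>0\}.
\]
For integer $q$, the function $\theta$ is the spontaneous magnetization. The phase transition is \emph{discontinuous}, or \emph{first-order}, if $\beta_c<\infty$ and $\theta(\beta_c)>0$.

Koteck\'y and Shlosman~\cite{KS82} proved that the Potts transition on $\bZ^n$, $n\ge2$, is first-order when $q$ is large in terms of $n$. Laanait, Messager, Miracle-Sol\'e, Ruiz and Shlosman~\cite{LMM91} extended this to real $q$. These results leave two basic problems.

The first concerns geometry. A transitive graph has $\beta_c<\infty$ if and only if it has superlinear growth~\cite{DGR20}. Is the transition then first-order for large $q$? On amenable graphs the known proofs use either reflections or contours that are connected in a local sense. Neither is available on, say, a Cayley graph of the Grigorchuk group or of a lamplighter group.

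The second concerns the number of colors. It is conjectured that the transition on $\bZ^n$ is discontinuous precisely above a threshold $Q(n)$, and that $Q(n)=2$ for $n\ge6$; see~\cite[Section~6.4]{Gri06}. The rigorous bounds move in the opposite direction: contour expansions require $q$ to be at least exponential in $n$. Is there any bound that does not depend on $n$?

To our knowledge both problems were open. We answer the first for all amenable graphs, and the second in full, with a single theorem.

\subsection{Our results}

Throughout, a \emph{transitive graph} is an infinite, connected, simple, vertex-transitive graph $G=(V,E)$ of finite degree $d$. We write $\nabla(U)$ for the set of edges with exactly one end in $U\subseteq V$, and $B(x,r)$ for the ball of radius $r$ about $x$. The graph is \emph{amenable} if $\inf|\nabla(U)|/|U|=0$ over finite nonempty $U$. It has \emph{superlinear growth} if $\sup_{r\ge1}|B(x,r)|/r=\infty$.

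\begin{theorem}\label{thm:main}
There is an absolute constant $q_0$ such that, for every real $q\ge q_0$ and every amenable transitive graph $G$ of superlinear growth,
\begin{enumerate}
\item $0<\beta_c<\infty$ and $\theta(\beta_c)>0$, and
\item the free measure $\phi^0_{\beta_c}$ has no infinite cluster almost surely.
\end{enumerate}
Moreover, $\beta_c=(2+o(1))\ln(q)/d$ and $\theta(\beta_c)\ge1-q^{-1+o(1)}$ as $q\to\infty$, uniformly in $G$.
\end{theorem}

For integer $q$, this says that at $\beta_c$ the $q$ magnetized Gibbs states coexist with a state that has no long-range order. The growth assumption is necessary, since otherwise $\beta_c=\infty$.

The graph enters the proof through one isoperimetric quantity. For $j\ge0$ let
\begin{equation}\label{eq:Psi}
\psi_j=\min\bigl\{|\nabla(U)|:2^j\le|U|<2^{j+1}\bigr\},\qquad \Psi=\Psi(G)=\sum_{j\ge0}\sqrt{d/\psi_j}.
\end{equation}
Note that $\psi_0=d$, so $\Psi\ge1$. We also write $\psi^*(N)=\min\{|\nabla(U)|:N\le|U|<\infty\}$. Theorem~\ref{thm:main} follows from the next result and the fact that $\Psi$ is at most an absolute constant on graphs of superlinear growth.

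\begin{theorem}\label{thm:quant}
Let $G$ be an amenable transitive graph with $\Psi<\infty$, and let $q\ge2\exp(100\Psi^2)$. Put $\kappa=1-6\Psi\sqrt{2/\ln(q/2)}$, so that $\kappa>1/7$. Then
\begin{enumerate}
\item\label{part:loc} $2\ln(q/2)<\beta_cd\le\bigl(\sqrt{2\ln q}+12\Psi\bigr)^2$,
\item\label{part:jump} $\theta(\beta_c)\ge1-2(q/2)^{-\kappa}>0$, and
\item\label{part:free} $\phi^0_{\beta_c}(|C_x|\ge N)\le q\,(q/2)^{-\kappa\psi^*(N)/d}$ for all $N\ge1$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:lattice}
For all $n\ge2$ and all real $q\ge e^{4000}$, the phase transition on $\bZ^n$ is discontinuous.
\end{corollary}

The constant is very far from the conjectured thresholds, which we do not establish. We also prove nothing about nonamenable graphs.

The main new ingredient is an upper bound on the probability of an interface, valid at every temperature. Sample $\omega$ from $\phi^1_\beta$. Color the infinite clusters \emph{red}, and color each finite cluster red independently with probability $1/q$. Let $R$ be the set of red vertices. For integer $q$, this is one color class of the Potts model with boundary condition of that color. Given $A\subseteq V$, label red vertices $1$ and the others $0$, and let $n_{ij}=n_{ij}(A)$ be the number of edges of $\nabla(A)$ whose end in $A$ has label $i$ and whose other end has label $j$.

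\begin{theorem}\label{thm:interface}
Let $G$ be an amenable transitive graph, $q\ge2$ and $\beta>0$. If $A$ or $V\setminus A$ is finite, then
\[
\bE\exp\bigl(\beta(n_{10}-n_{00})\bigr)\le\exp\bigl(\beta|\nabla(A)|/2\bigr).
\]
\end{theorem}

In particular, the probability that every edge of $\nabla(A)$ leads from a red vertex to a non-red vertex is at most $e^{-\beta|\nabla(A)|/2}$.

\subsection{An overview of techniques}

Near the transition we have $\beta\approx2\ln(q)/d$, so an interface with $b$ edges should have weight about $q^{-b/d}$. Two things must be proved to turn this into a Peierls argument.

\textbf{Entropy.} A bound of the form $C^b$ on the number of interfaces forces $q\ge C^d$. Carlson, Davies, Fraiman, Kolla, Potukuchi and Yap~\cite{CDF22} saw how to do better in their work on algorithms for the Potts model. Using Karger's contraction algorithm~\cite{Kar93}, they showed that a $d$-regular expander has only $d^{O(b/d)}$ connected sets through a given vertex with boundary $b$, so that $q$ need only be polynomial in $d$. We follow their idea that random contraction makes the entropy of a cut scale with $b/d$.

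For our purposes it needs two refinements, both taken from recent work on percolation. First, if one always contracts a smallest group of vertices, then expansion can be replaced by weak isoperimetry. This rule comes from the 2026 proof, found by an AI, that isoperimetric dimension greater than one implies $p_c<1$; see the account in~\cite[Section~1.3]{HST26}. Second, the factor $\ln d$ left in the exponent is real, because a set can be enlarged by any one of its many neighbors. Hartarsky, Severo and Teixeira~\cite{HST26} remove it by weighting each cut with the probability that it is \emph{cohesive}. Our Lemma~\ref{lem:enum} is a variant of their inequality, for which we give a short proof by a union bound over runs of the algorithm.

\textbf{Energy.} No symmetry exchanges the ordered and disordered phases, so an interface cannot be erased by flipping one side. One must compare the free and wired partition functions of the enclosed region, with no error proportional to its volume. This is what chessboard estimates and Pirogov--Sinai theory achieve on lattices.

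We use supermodularity instead. After a surface correction, the logarithms of both partition functions are supermodular functions of the domain. Adding the vertices in a random order shows that each is at most $f$ times the volume, where $f$ is a constant that on an amenable graph is the same for both. Thus neither side of an interface can gain free energy in the bulk, and the surface correction is exactly the factor in Theorem~\ref{thm:interface}. The random ordering is a classical device for entropy on amenable groups~\cite{Kie75}, and the resulting bound is of Shearer type; compare~\cite{DFR16}.

\subsection{Related work}

On $\bZ^2$ the transition is continuous for $1\le q\le4$~\cite{DST17} and discontinuous for $q>4$~\cite{DGH21}. On the complete graph the threshold is $q=2$~\cite{BGJ96}. Biskup and Chayes~\cite{BC03} proved discontinuity on $\bZ^n$ for each integer $q\ge3$ when $n$ is large in terms of $q$. Their proof uses reflection positivity, which fails for non-integer $q$~\cite{Bis98}. Even for integer $q$, their range and that of~\cite{KS82} do not combine to give Corollary~\ref{cor:lattice}. First-order transitions are also known for Potts models on lattices with sufficiently spread-out interactions~\cite{BCC06,GM07}.

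Beyond lattices, large $q$ has been studied on nonamenable graphs~\cite{Jon99,HJL02} and on random regular graphs~\cite{HJP23}, where a boundary is comparable in size to the set it encloses. Cannon, Helmuth and Perkins~\cite{CHP24} develop Pirogov--Sinai theory for the hard-core model on graphs whose cycle space is generated by short cycles. We make no assumption of this kind. Randomized algorithms were introduced as a way of counting cutsets in infinite graphs by Easo, Severo and Tassion~\cite{EST25}. That paper and~\cite{HST26} concern independent percolation.

\subsection{Organization}

Section~\ref{sec:prelim} collects standard facts. In Section~\ref{sec:disc} we prove Theorem~\ref{thm:quant}, assuming Theorem~\ref{thm:interface} and Lemmas~\ref{lem:enum} and~\ref{lem:density}. The enumeration result, Lemma~\ref{lem:enum}, is proved in Section~\ref{sec:enum}. Section~\ref{sec:pf} proves Theorem~\ref{thm:interface} and Lemma~\ref{lem:density}. In Section~\ref{sec:iso} we bound $\Psi$ and deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:lattice}. Section~\ref{sec:conclusion} lists what remains open.

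\section{Preliminaries}\label{sec:prelim}

\subsection{Random cluster measures}\label{sec:rc}

For finite $\Lambda\subset V$, let $E(\Lambda)$ be the set of edges with both ends in $\Lambda$, and let $E^+(\Lambda)=E(\Lambda)\cup\nabla(\Lambda)$. For disjoint $X$ and $Y$, let $e(X,Y)$ be the number of edges between them. Write $k_\Lambda(\omega)$ for the number of components of $(V,\omega)$ contained in $\Lambda$. The free and wired partition functions are
\[
Z^0_q(\Lambda)=\sum_{\omega\subseteq E(\Lambda)}(e^\beta-1)^{|\omega|}q^{k_\Lambda(\omega)},\qquad
Z^1_q(\Lambda)=\sum_{\omega\subseteq E^+(\Lambda)}(e^\beta-1)^{|\omega|}q^{k_\Lambda(\omega)},
\]
and $\phi^0_\Lambda,\phi^1_\Lambda$ are the corresponding probability measures. We omit the subscript $q$ when no confusion can arise.

We use the following standard facts for $q\ge1$; see~\cite[Chapters 3--5]{Gri06} and~\cite{HJL02}.
\begin{enumerate}[label=(F\arabic*)]
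\item\label{F1} On increasing events, $\phi^0_\Lambda\le\phi^1_\Lambda$. Both measures increase with $\beta$, the free measure increases with $\Lambda$, and the wired measure decreases with $\Lambda$.
\item\label{F2} The limits $\phi^0_\beta$ and $\phi^1_\beta$ as $\Lambda\uparrow V$ exist, are invariant under automorphisms, and are tail-trivial.
\item\label{F3} The probability $\phi^1_\Lambda(C_x\not\subseteq\Lambda)$ decreases to $\theta(\beta)$ as $\Lambda\uparrow V$, and $\theta$ is nondecreasing and right-continuous. The $\phi^0_\beta$-probability of an increasing event that depends on finitely many edges is left-continuous in $\beta$.
\end{enumerate}
It is also immediate from~\eqref{eq:Z} that, for a cluster weight at least $1$,
\begin{equation}\label{eq:edge}
\text{adding one edge to a graph multiplies its partition function by at most }e^\beta.
\end{equation}

\subsection{The red set}

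We single out one color as in~\cite{BGJ96}. Let $q\ge2$ and sample $\omega$ from $\phi^1_\Lambda$. Color red every cluster not contained in $\Lambda$, and each other cluster independently with probability $1/q$. Call the joint law $\bP_\Lambda$. Writing $q=1+(q-1)$ shows that $\bP_\Lambda(R\cap\Lambda=X)=W^1_\Lambda(X)/Z^1(\Lambda)$, where
\[
W^0_\Lambda(X)=e^{\beta|E(X)|}Z^0_{q-1}(\Lambda\setminus X),\qquad W^1_\Lambda(X)=e^{\beta e(X,V\setminus\Lambda)}W^0_\Lambda(X).
\]
In the same way, $\sum_{X\subseteq\Lambda}W^0_\Lambda(X)=Z^0(\Lambda)$. Given $R$, the edges with two red ends belong to $\omega$ independently with probability $1-e^{-\beta}$.

By~\ref{F3}, the $\phi^1_\Lambda$-probability that $C_x\subseteq\Lambda$ and $|C_x|\ge N$ tends to $\phi^1_\beta(N\le|C_x|<\infty)$, which vanishes as $N\to\infty$. Hence $\bP_\Lambda$ converges weakly to the law $\bP$ of $(\omega,R)$ described before Theorem~\ref{thm:interface}. The description of the edges with two red ends passes to the limit.

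\subsection{Boundaries}

On an amenable graph we fix a \emph{F\o lner sequence}, that is, finite sets $\Lambda$ with $|\nabla(\Lambda)|/|\Lambda|\to0$. For each $L$, the fraction of $x\in\Lambda$ with $B(x,L)\subseteq\Lambda$ tends to $1$ along this sequence. We also need the following form of a theorem of Mader~\cite{Mad71}.

\begin{lemma}\label{lem:mader}
In a transitive graph, $|\nabla(U)|\ge d$ for every finite nonempty $U$.
\end{lemma}

\begin{proof}
Let $U$ minimize $|\nabla(U)|$, and subject to this minimize $|U|$. Suppose an automorphic image $U'$ of $U$ meets $U$. Since $|\nabla(U\cap U')|+|\nabla(U\cup U')|\le2|\nabla(U)|$, the set $U\cap U'$ also has minimum boundary, and so $U'=U$. It follows that every vertex of $U$ lies on the same number $r\ge1$ of boundary edges. Then $d\le|U|-1+r\le r|U|=|\nabla(U)|$.
\end{proof}

\section{Discontinuity of the phase transition}\label{sec:disc}

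\subsection{Sketch of the argument}

We show that when $\beta d$ is large, $\theta(\beta)$ is either zero or close to one. We add an independent percolation to the red set and look at its monochromatic components. The boundary of such a component is a \emph{blocked} cut, and Theorem~\ref{thm:interface} makes each given cut unlikely to be blocked. A smallest blocked cut is cohesive, so the enumeration lemma lets us sum over cuts. It follows that finite components are rare, and that red and non-red infinite components cannot coexist. Hence, as soon as an infinite red cluster exists, almost every vertex is red.

\subsection{Blocked cuts}

In this section $G$ is an amenable transitive graph with $\Psi<\infty$, and $q\ge2$. Until Section~\ref{sec:proof} we assume that $\beta d\ge200\Psi^2$, and we put
\begin{equation}\label{eq:alpha}
\alpha=\frac\beta2-6\Psi\sqrt{\frac\beta d}.
\end{equation}
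On this range $\alpha$ increases with $\beta$, and $\alpha\ge\beta/14$.

Let $(\xi_e)_{e\in E}$ be independent exponential variables of rate $\beta$, independent of $R$. An edge $e$ is \emph{active} if both of its ends are red and $\xi_e\le1$, or if it has a non-red end and $\xi_e\le2$. An edge is \emph{monochromatic} if both ends are red or both are non-red. Let $K_x$ be the component of $x$ in the graph of active monochromatic edges.

Given $R$, the active edges inside $R$ have the same law as the edges of $\omega$ inside $R$. Therefore
\begin{equation}\label{eq:dictionary}
\bP(x\in R,\ N\le|K_x|<\infty)=\frac1q\,\phi^1_\beta(N\le|C_x|<\infty),\qquad \bP(x\notin R)=\Bigl(1-\frac1q\Bigr)(1-\theta).
\end{equation}
Also, by~\ref{F2}, if $\theta>0$ then almost surely there is an infinite red component.

Let $A\subseteq V$, and let $xy$ be an edge with $x\in A$ and $y\notin A$. We say that $xy$ is \emph{blocked for $A$} if it is inactive, or if $x$ is red and $y$ is not.

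\begin{lemma}\label{lem:blocked}
If $A$ or $V\setminus A$ is finite, then the probability that all edges of $\nabla(A)$ are blocked for $A$ is at most $e^{-\beta|\nabla(A)|/2}$.
\end{lemma}

\begin{proof}
Let $b=|\nabla(A)|=n_{11}+n_{10}+n_{01}+n_{00}$. Given $R$, the probability is
\[
e^{-\beta(n_{11}+2n_{00}+2n_{01})}\le e^{-\beta b}\,e^{\beta(n_{10}-n_{00})}.
\]
Take expectations and apply Theorem~\ref{thm:interface}.
\end{proof}

Fix a finite set $\Lambda$ and a set $S\subseteq V\setminus\Lambda$. Let
\[
\cA(\Lambda,S)=\{A:S\subseteq A\subseteq S\cup\Lambda\},\qquad \Pi(A)=\nabla(A)\cap E^+(\Lambda).
\]
We call $A\in\cA(\Lambda,S)$ \emph{blocked} if all edges of $\Pi(A)$ are blocked for $A$. Adapting a definition from~\cite{HST26}, we call $A$ \emph{cohesive} if the following holds for every $W\subseteq\Lambda$ that is contained in $A$ or disjoint from $A$:
\begin{equation}\label{eq:cohesive}
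\text{if }|\nabla(W)\cap\Pi(A)|>\tfrac12|\nabla(W)|,\text{ then }\xi_e\le2\text{ for some }e\in\nabla(W)\setminus\Pi(A).
\end{equation}
The next lemma is proved in Section~\ref{sec:enum}.

\begin{lemma}\label{lem:enum}
For all $\Lambda$ and $S$ as above,
\[
\sum_{A\in\cA(\Lambda,S)}\bP(A\text{ is cohesive})\exp\Bigl(-6\Psi\sqrt{\beta/d}\;|\Pi(A)|\Bigr)\le1.
\]
\end{lemma}

Our Peierls bound is a short consequence.

\begin{lemma}\label{lem:peierls}
Suppose that $\bP(A\text{ is blocked})\le Me^{-\beta|\Pi(A)|/2}$ for all $A\in\cA(\Lambda,S)$. Let $\mathcal E_b$ be the event that some member of $\cA(\Lambda,S)$ is blocked and that every blocked member has $|\Pi(A)|\ge b$. Then $\bP(\mathcal E_b)\le Me^{-\alpha b}$.
\end{lemma}

\begin{proof}
On $\mathcal E_b$, let $A$ be a blocked member with $|\Pi(A)|$ minimum. We claim that $A$ is cohesive. Suppose that $W$ violates~\eqref{eq:cohesive}, and let $A'=A\mathbin\triangle W\in\cA(\Lambda,S)$. Then $\Pi(A')=\Pi(A)\mathbin\triangle\nabla(W)$ is smaller than $\Pi(A)$. The edges of $\nabla(W)\setminus\Pi(A)$ have $\xi_e>2$, so they are inactive. The edges of $\Pi(A)\setminus\nabla(W)$ have no end in $W$, so they are blocked for $A'$ just as they were for $A$. Thus $A'$ is blocked, a contradiction.

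Whether a given $A$ is blocked depends on $R$ and on $(\xi_e)_{e\in\Pi(A)}$. Whether it is cohesive depends only on the other variables $\xi_e$. The two events are therefore independent, and
\[
\bP(\mathcal E_b)\le\sum_{A:|\Pi(A)|\ge b}Me^{-\beta|\Pi(A)|/2}\,\bP(A\text{ is cohesive})\le Me^{-\alpha b}
\]
by~\eqref{eq:alpha} and Lemma~\ref{lem:enum}.
\end{proof}

\subsection{Finite components are rare}

\begin{lemma}\label{lem:finite}
For every vertex $x$ and every $N\ge1$,
\begin{enumerate}
\item\label{fin1} $\bP(x\in R,\ N\le|K_x|<\infty)\le e^{-\alpha\psi^*(N)}$, and
\item\label{fin2} $\bP(x\notin R,\ |K_x|<\infty)\le e^{-\alpha d}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda=B(x,r)\setminus\{x\}$ with $r\ge1$. It suffices to prove both bounds with the extra condition $K_x\subseteq B(x,r)$, and then let $r\to\infty$. We take $S=\{x\}$ for part~\eqref{fin1} and $S=V\setminus B(x,r)$ for part~\eqref{fin2}. In both cases every $A\in\cA(\Lambda,S)$ is finite or cofinite and has $\Pi(A)=\nabla(A)$. By Lemma~\ref{lem:blocked}, we may apply Lemma~\ref{lem:peierls} with $M=1$.

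If $x\in R$, then $A=K_x$ is blocked. Every blocked $A$ contains $x$ and hence contains $K_x$, because an active monochromatic edge is never blocked. So every blocked $A$ has $|\nabla(A)|\ge\psi^*(N)$, which proves~\eqref{fin1}.

If $x\notin R$, then $A=V\setminus K_x$ is blocked. Every member of $\cA(\Lambda,S)$ has a finite complement containing $x$, so it has $|\nabla(A)|\ge d$ by Lemma~\ref{lem:mader}. This proves~\eqref{fin2}.
\end{proof}

\subsection{Infinite components do not coexist}

\begin{lemma}\label{lem:coexist}
Almost surely, there is not both an infinite red component and an infinite non-red component.
\end{lemma}

\begin{proof}
Suppose otherwise. Call a vertex $z$ \emph{mixed} if $B(z,L)$ meets infinite components of both kinds. We can fix $L$ so that $z$ is mixed with some probability $a>0$, which by invariance does not depend on $z$. Let $D=|B(z,L)|$.

Let $\Lambda$ run through the F\o lner sequence, and let $Y$ be the number of mixed $z$ with $B(z,L)\subseteq\Lambda$. Eventually $\bE Y\ge2a|\Lambda|/3$. Since $Y\le|\Lambda|$, this gives
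\[
\bP(Y\ge a|\Lambda|/3)\ge a/3.
\]

Let $\Gamma$ be the set of vertices outside $\Lambda$ with a neighbor in $\Lambda$, and first consider $S=R\cap\Gamma$. The set $R\cap(\Lambda\cup\Gamma)$ is a blocked member of $\cA(\Lambda,S)$. Let $A$ be any blocked member. From a vertex $x\in\Lambda$ with $|K_x|=\infty$, follow a path in $K_x$ until it first reaches $\Gamma$. The edges of this path lie in $E^+(\Lambda)$ and are active and monochromatic, so none belongs to $\Pi(A)$. Its last vertex is in $A$ if and only if it is red. Hence $x\in A$ if and only if $x$ is red. It follows that each ball counted by $Y$ contains an edge of $\Pi(A)$. An edge lies in at most $D$ balls, so $|\Pi(A)|\ge Y/D$.

Now fix any $S\subseteq\Gamma$ and $A\in\cA(\Lambda,S)$, and let $U=A\cap\Lambda$. The sets $\Pi(A)$ and $\nabla(U)$ agree on $E(\Lambda)$, and their other edges lie in $\nabla(\Lambda)$. Given $R$, the edges of $\nabla(U)$ are blocked for $U$ independently, each with probability at least $e^{-2\beta}$. Lemma~\ref{lem:blocked} for $U$ therefore gives
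\[
\bP(A\text{ is blocked})\le e^{2\beta|\nabla(\Lambda)|}e^{-\beta|\nabla(U)|/2}\le e^{3\beta|\nabla(\Lambda)|}e^{-\beta|\Pi(A)|/2}.
\]
Apply Lemma~\ref{lem:peierls} and sum over the at most $2^{|\nabla(\Lambda)|}$ choices of $S$. We obtain
\[
\frac a3\le\bigl(2e^{3\beta}\bigr)^{|\nabla(\Lambda)|}\exp\Bigl(-\frac{\alpha a|\Lambda|}{3D}\Bigr).
\]
The right-hand side tends to zero along the F\o lner sequence, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:quant}}\label{sec:proof}

We need one more estimate, which is proved in Section~\ref{sec:pf}.

\begin{lemma}\label{lem:density}
For all $q\ge2$ and $\beta>0$ we have $\theta(\beta)\le\bP(x\in R)\le e^{\beta d/2}/q$.
\end{lemma}

Let $\beta_0=2\ln(q/2)/d$, and let $\alpha_0$ be the corresponding value of $\alpha$. The hypothesis on $q$ says that $\beta_0d\ge200\Psi^2$. Moreover,
\[
\alpha_0d=\kappa\ln(q/2)\ge200/14>14.
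\]

Let $\beta\ge\beta_0$ and suppose that $\theta(\beta)>0$. Almost surely there is an infinite red component, so by Lemma~\ref{lem:coexist} every non-red component is finite. Then~\eqref{eq:dictionary} and Lemma~\ref{lem:finite}\eqref{fin2} give $(1-1/q)(1-\theta)\le e^{-\alpha d}$. As $q\ge2$, we have shown that
\begin{equation}\label{eq:gap}
\text{for all }\beta\ge\beta_0,\quad\text{either }\theta(\beta)=0\text{ or }\theta(\beta)\ge1-2(q/2)^{-\kappa}>\tfrac12.
\end{equation}
Lemma~\ref{lem:density} gives $\theta(\beta_0)\le1/2$, so $\theta(\beta_0)=0$ and $\beta_c\ge\beta_0$.

Next, \eqref{eq:dictionary} and Lemma~\ref{lem:finite}\eqref{fin1} with $N=1$ give $(1-\theta)/q\le e^{-\alpha d}$ for $\beta\ge\beta_0$. Thus $\theta>0$ whenever $\alpha d>\ln q$. Since $\alpha d=\frac12\sqrt{\beta d}\,(\sqrt{\beta d}-12\Psi)$, this holds when $\sqrt{\beta d}>\sqrt{2\ln q}+12\Psi$. This is the upper bound in part~\eqref{part:loc}.

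For $\beta>\beta_c$ the second alternative in~\eqref{eq:gap} holds, so part~\eqref{part:jump} follows by right-continuity. In particular $\beta_c\ne\beta_0$, which completes part~\eqref{part:loc}.

Finally, let $\beta_0\le\beta<\beta_c$. All clusters of $\phi^1_\beta$ are finite, so by~\ref{F1}, \eqref{eq:dictionary} and Lemma~\ref{lem:finite}\eqref{fin1},
\[
\phi^0_\beta(|C_x|\ge N)\le\phi^1_\beta(N\le|C_x|<\infty)\le qe^{-\alpha_0\psi^*(N)}.
\]
The event $\{|C_x|\ge N\}$ is increasing and depends on finitely many edges. Letting $\beta\uparrow\beta_c$ and using~\ref{F3} proves part~\eqref{part:free}.\qed

\section{Enumerative results}\label{sec:enum}

As in Karger's bound on the number of cuts, we describe a randomized algorithm and bound from below the probability that it outputs a given cut.

\begin{proof}[Proof of Lemma~\ref{lem:enum}]
The algorithm maintains a partition of $V$ into groups. Two groups, possibly empty, are \emph{terminal}; initially they are $S$ and $V\setminus(S\cup\Lambda)$. The other groups are \emph{free}; initially they are the singletons of $\Lambda$. For $t=1,\dots,|\Lambda|$ do the following.
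\begin{itemize}
\item[I.] Select a free group $W_t$ of minimum size, breaking ties by a fixed rule.
\item[II.] Pick an edge $e_t\in\nabla(W_t)$ uniformly at random, and merge $W_t$ into the group containing the other end of $e_t$. The merged group is terminal if that group was terminal.
\end{itemize}
At the end only the terminal groups remain, and the algorithm outputs the first of them, which is a member of $\cA(\Lambda,S)$. A \emph{run} is a possible sequence $\rho=(e_1,\dots,e_{|\Lambda|})$. Its edges are distinct, and its probability is $\prod_t1/b_t$, where $b_t=|\nabla(W_t)|$. Let $\pi(A)$ be the probability that the output is $A$. Since $\sum_A\pi(A)=1$, it suffices to prove that
\begin{equation}\label{eq:goal}
\bP(A\text{ is cohesive})\le\pi(A)\exp\Bigl(6\Psi\sqrt{\beta/d}\;|\Pi(A)|\Bigr).
\end{equation}

Fix $A$. A run outputs $A$ if and only if it picks no edge of $\Pi(A)$, and then every $W_t$ is contained in $A$ or disjoint from it. Let $m_t=|\nabla(W_t)\cap\Pi(A)|$, and call step $t$ \emph{tight} if $m_t>b_t/2$.

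When $A$ is cohesive we can steer the algorithm to $A$. At a step that is not tight, pick uniformly among the $b_t-m_t$ edges of $\nabla(W_t)\setminus\Pi(A)$. At a tight step, pick an edge of $\nabla(W_t)\setminus\Pi(A)$ with $\xi_e\le2$, which exists by~\eqref{eq:cohesive}. The probabilities of the steered runs sum to one, so
\[
\one\{A\text{ is cohesive}\}\le\sum_{\rho\text{ outputs }A}\ \prod_{t\text{ not tight}}\frac1{b_t-m_t}\ \prod_{t\text{ tight}}\one\{\xi_{e_t}\le2\}.
\]
The edges of a run are distinct, and $\bP(\xi_e\le2)\le2\beta$. Taking expectations gives
\begin{equation}\label{eq:runs}
\bP(A\text{ is cohesive})\le\sum_{\rho\text{ outputs }A}\ \prod_t\frac{r_t}{b_t},\qquad\text{where }
r_t=\begin{cases}b_t/(b_t-m_t)&\text{if $t$ is not tight,}\\ 2\beta b_t&\text{if $t$ is tight.}\end{cases}
\end{equation}

We claim that in both cases
\begin{equation}\label{eq:step}
\ln r_t\le2m_t\sqrt{2\beta/b_t}.
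\end{equation}
If $t$ is not tight, then $\ln r_t\le2m_t/b_t$, and $1/b_t\le\sqrt{2\beta/b_t}$ because $2\beta b_t\ge2\beta d\ge1$. If $t$ is tight, then $\ln r_t\le\sqrt{2\beta b_t}=b_t\sqrt{2\beta/b_t}$, and $b_t<2m_t$.

It remains to sum~\eqref{eq:step} over $t$. When a group is selected, it either joins a terminal group or merges with a free group that is at least as large. So, for each $j$, a given vertex lies in at most one selected group with $2^j\le|W_t|<2^{j+1}$, and such a group has $b_t\ge\psi_j$. An edge of $\Pi(A)$ is counted by $m_t$ only if one of its two ends lies in $W_t$. Hence
\[
\sum_t\frac{m_t}{\sqrt{b_t}}\le2|\Pi(A)|\sum_{j\ge0}\frac1{\sqrt{\psi_j}}=\frac{2\Psi|\Pi(A)|}{\sqrt d}.
\]
Thus $\sum_t\ln r_t\le4\sqrt2\,\Psi\sqrt{\beta/d}\,|\Pi(A)|$ for every run that outputs $A$. Since $4\sqrt2<6$, inequality~\eqref{eq:runs} gives~\eqref{eq:goal}.
\end{proof}

\section{Inequalities for partition functions}\label{sec:pf}

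In this section $G$ is any amenable transitive graph, $q\ge2$ and $\beta>0$.

\subsection{Supermodular functions}

\begin{lemma}\label{lem:super}
Let $F$ be an automorphism-invariant function on the finite subsets of $V$, with $F(\emptyset)=0$. Suppose that the increments $D_x(\Lambda)=F(\Lambda\cup\{x\})-F(\Lambda)$, for $x\notin\Lambda$, are bounded and are nondecreasing in $\Lambda$. Then $F(\Lambda)/|\Lambda|$ has a limit $f$ along the F\o lner sequence, and for every finite $U$,
\[
F(U)\le f|U|\le\lim_{\Lambda\uparrow V}\bigl(F(\Lambda)-F(\Lambda\setminus U)\bigr).
\]
\end{lemma}

\begin{proof}
Extend $D_x$ to infinite sets not containing $x$ by taking the supremum over finite subsets. Give the vertices independent uniform labels in $[0,1]$, and write $X_{<x}$ for the set of vertices of $X$ whose label is smaller than that of $x$. Define $f=\bE D_x(V_{<x})$. By transitivity this does not depend on $x$.

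Adding the vertices of $U$ in order of their labels gives
\[
F(U)=\sum_{x\in U}\bE D_x(U_{<x})\le f|U|.
\]
Similarly, for $\Lambda\supseteq U$,
\[
F(\Lambda)-F(\Lambda\setminus U)=\sum_{x\in U}\bE D_x\bigl((\Lambda\setminus U)\cup U_{<x}\bigr)\ge\sum_{x\in U}\bE D_x(\Lambda_{<x}).
\]
The left-hand side is bounded and nondecreasing in $\Lambda$, and the right-hand side tends to $f|U|$ by monotone convergence.

Finally, if $B(x,L)\subseteq\Lambda$, then $\bE D_x(\Lambda_{<x})$ lies between $\bE D_x(B(x,L)_{<x})$ and $f$. The former does not depend on $x$ and tends to $f$ as $L\to\infty$. The increments are bounded, so $F(\Lambda)/|\Lambda|\to f$ along the F\o lner sequence.
\end{proof}

We apply the lemma to
\[
F^0(\Lambda)=\ln Z^0(\Lambda)\qquad\text{and}\qquad F^1(\Lambda)=\ln Z^1(\Lambda)-\frac\beta2|\nabla(\Lambda)|.
\]

\begin{lemma}\label{lem:pressure}
There is a constant $f$ such that, for $i\in\{0,1\}$ and every finite $U$,
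\[
F^i(U)\le f|U|\le\lim_{\Lambda\uparrow V}\bigl(F^i(\Lambda)-F^i(\Lambda\setminus U)\bigr).
\]
\end{lemma}

\begin{proof}
Let $x\in\Lambda$ and $\Lambda'=\Lambda\setminus\{x\}$. The free configurations in which $x$ is isolated have total weight $qZ^0(\Lambda')$, so
\[
F^0(\Lambda)-F^0(\Lambda')=\ln q-\ln\phi^0_\Lambda(x\text{ is isolated}).
\]
This is nondecreasing in $\Lambda$ by~\ref{F1}, and it lies in $[\ln q,\ln q+\beta d]$ by~\eqref{eq:edge}.

Let $s=e(\{x\},V\setminus\Lambda)$. For $X\ni x$ we have $W^1_\Lambda(X)=e^{\beta s}W^1_{\Lambda'}(X\setminus\{x\})$, and so $\bP_\Lambda(x\in R)=e^{\beta s}Z^1(\Lambda')/Z^1(\Lambda)$. Since $|\nabla(\Lambda)|-|\nabla(\Lambda')|=2s-d$, we get
\begin{equation}\label{eq:wiredincrement}
F^1(\Lambda)-F^1(\Lambda')=\frac{\beta d}2-\ln\bP_\Lambda(x\in R).
\end{equation}
Here $\bP_\Lambda(x\in R)=\frac1q+(1-\frac1q)\phi^1_\Lambda(C_x\not\subseteq\Lambda)$ lies in $[1/q,1]$ and is nonincreasing in $\Lambda$.

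Thus Lemma~\ref{lem:super} applies to both functions. By~\eqref{eq:edge} we have $Z^0(\Lambda)\le Z^1(\Lambda)\le e^{\beta|\nabla(\Lambda)|}Z^0(\Lambda)$, so $|F^1(\Lambda)-F^0(\Lambda)|\le\beta|\nabla(\Lambda)|/2$. The two limits along the F\o lner sequence are therefore equal.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:density}]
Apply Lemma~\ref{lem:pressure} with $U=\{x\}$. It gives $f\ge F^0(\{x\})=\ln q$, and, by~\eqref{eq:wiredincrement}, $f\le\beta d/2-\ln\bP(x\in R)$. Infinite clusters are red, so $\theta\le\bP(x\in R)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:interface}}

Let $U$ be whichever of $A$ and $V\setminus A$ is finite, and let $b=|\nabla(U)|$. Let $\Lambda$ be a finite set containing $U$ and all its neighbors. We bound
\[
I_\Lambda=\bE_\Lambda\exp\bigl(\beta(n_{10}-n_{00})\bigr),
\]
which converges to the required expectation as $\Lambda\uparrow V$.

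For $Y\subseteq\Lambda\setminus U$ put $\widetilde W(Y)=e^{\beta e(Y,V\setminus\Lambda)}W^0_{\Lambda\setminus U}(Y)$. This is the weight of the red set $Y$ in the wired model on $\Lambda$ after $U$ has been deleted from the graph. Let $X\subseteq\Lambda$ be a red set, and consider deleting the edges of $\nabla(U)$. Each edge with two red ends contributes a factor $e^\beta$ to $W^1_\Lambda(X)$. By~\eqref{eq:edge} with cluster weight $q-1\ge1$, each edge with two non-red ends contributes at most $e^\beta$. The other edges do not contribute. Hence
\begin{equation}\label{eq:split}
W^1_\Lambda(X)\,e^{\beta(n_{10}-n_{00})}\le e^{\beta(n_{11}+n_{10})}\,W^0_U(X\cap U)\,\widetilde W(X\setminus U).
\end{equation}
Note that $n_{11}+n_{10}$ counts the edges of $\nabla(A)$ whose end in $A$ is red. The factor $e^{\beta(n_{11}+n_{10})}$ therefore puts a wired boundary condition on the side $A$.

\textbf{Case 1: $A=V\setminus U$.} The right-hand side of~\eqref{eq:split} equals $W^0_U(X\cap U)\,W^1_{\Lambda\setminus U}(X\setminus U)$. Summing over $X$, and using $|\nabla(\Lambda\setminus U)|=|\nabla(\Lambda)|+b$, we get
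\[
I_\Lambda\le\frac{Z^0(U)\,Z^1(\Lambda\setminus U)}{Z^1(\Lambda)}=\exp\Bigl(\frac{\beta b}2+F^0(U)-\bigl(F^1(\Lambda)-F^1(\Lambda\setminus U)\bigr)\Bigr).
\]
By Lemma~\ref{lem:pressure}, the limit of the right-hand side is at most $e^{\beta b/2}$.

\textbf{Case 2: $A=U$.} Now the right-hand side of~\eqref{eq:split} equals $W^1_U(X\cap U)\,\widetilde W(X\setminus U)$. Let $\mathcal I$ be the decreasing event that every vertex of $U$ is isolated in $\omega$. By~\ref{F1},
\[
\frac{\sum_Y\widetilde W(Y)}{Z^1(\Lambda)}=q^{-|U|}\phi^1_\Lambda(\mathcal I)\le q^{-|U|}\phi^0_\Lambda(\mathcal I)=\frac{Z^0(\Lambda\setminus U)}{Z^0(\Lambda)}.
\]
Summing~\eqref{eq:split} over $X$ therefore gives
\[
I_\Lambda\le\frac{Z^1(U)\,Z^0(\Lambda\setminus U)}{Z^0(\Lambda)}=\exp\Bigl(\frac{\beta b}2+F^1(U)-\bigl(F^0(\Lambda)-F^0(\Lambda\setminus U)\bigr)\Bigr).
\]
Again by Lemma~\ref{lem:pressure}, the limit is at most $e^{\beta b/2}$.\qed

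\section{Isoperimetry in transitive graphs}\label{sec:iso}

\begin{proof}[Proof of Corollary~\ref{cor:lattice}]
The lattice $\bZ^n$ is amenable and has $d=2n$. The Loomis--Whitney inequality gives $|\nabla(U)|\ge2n|U|^{1-1/n}\ge d|U|^{1/2}$ for $n\ge2$. So $\Psi\le\sum_{j\ge0}2^{-j/4}<6.3$ and $2\exp(100\Psi^2)<e^{4000}$. Now apply Theorem~\ref{thm:quant}.
\end{proof}

For general graphs we use two known results. The first is the lowest nontrivial case of the finitary form of Gromov's theorem due to Tessera and Tointon.

\begin{theorem}[{\cite{TT24}}]\label{thm:TT}
There is an absolute constant $c>0$ such that every transitive graph of degree $d$ and superlinear growth satisfies $|B(x,r)|\ge cdr^2$ for all integers $r\ge1$.
\end{theorem}

The second is the inequality of Coulhon and Saloff-Coste, in its version for transitive graphs.

\begin{theorem}[{\cite[Lemma~10.46]{LP16}}]\label{thm:CSC}
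In a transitive graph, let $r(s)$ be the least radius of a ball with at least $s$ vertices. Then $|\nabla(U)|\ge|U|/(2r(2|U|))$ for every finite nonempty $U$.
\end{theorem}

The following consequence is a mild variant of the isoperimetric estimate used in~\cite{HST26}.

\begin{proposition}\label{prop:Psi}
There is an absolute constant $\Psi_0$ such that $\Psi(G)\le\Psi_0$ for every transitive graph $G$ of superlinear growth.
\end{proposition}

\begin{proof}
Let $|U|=s$. If $s\le d/2$, then each vertex of $U$ has at least $d/2$ neighbors outside $U$, so $|\nabla(U)|\ge ds/2$. If $s>d/4$, then Theorem~\ref{thm:TT} gives $r(2s)\le\lceil\sqrt{2s/(cd)}\,\rceil=O(\sqrt{s/d})$. In that case Theorem~\ref{thm:CSC} gives $|\nabla(U)|\ge c'\sqrt{ds}$ for an absolute constant $c'>0$. Therefore
\[
\Psi\le\sum_{j:2^j\le d/4}2^{(1-j)/2}+\frac1{\sqrt{c'}}\sum_{j:2^j>d/4}\Bigl(\frac d{2^j}\Bigr)^{1/4},
\]
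and both geometric series are bounded by absolute constants.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $q_0=2\exp(100\Psi_0^2)$ and apply Theorem~\ref{thm:quant}. Its first two parts give $0<\beta_c<\infty$ and $\theta(\beta_c)>0$. Since $\Psi<\infty$ we have $\psi^*(N)\to\infty$, so its third part shows that $\phi^0_{\beta_c}$ has no infinite cluster. The asymptotic statements follow because $\Psi\le\Psi_0$, and hence $\kappa=1-O(1/\sqrt{\ln q})$ uniformly in $G$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

\subsection{Fewer colors}

No constant below $4$ can serve as $q_0$, because of $\bZ^2$. For $\bZ^n$ with $n$ large, a natural next step is to prove discontinuity for every real $q>2$. Our argument needs $\beta d$ to be large, whereas $\beta_cd$ should be close to $2$ when $q$ is close to $2$ and $n$ is large. Reaching that range would require a version of Theorem~\ref{thm:interface} in which the wired boundary condition is replaced by one that matches the density of the ordered phase.

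\subsection{Nonamenable graphs}

Amenability is used twice: to identify the constants $f$ for $F^0$ and $F^1$ in Lemma~\ref{lem:pressure}, and to discard the boundary terms in Lemma~\ref{lem:coexist}. Lemma~\ref{lem:enum} and Proposition~\ref{prop:Psi} do not need it. We expect that it can be dropped from the first part of Theorem~\ref{thm:main}.

\begin{conjecture}
There is an absolute constant $q_1$ such that $\theta(\beta_c)>0$ for every $q\ge q_1$ and every transitive graph of superlinear growth.
\end{conjecture}

\end{document}
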